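\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{OP}{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bkt}{\beta_{\mathrm{BKT}}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\title[Sak's criterion for the planar XY model]{Sak's criterion and the crossover exponent for the planar XY model via an extension of the spin field to the half-space}
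\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the XY model on $\Z^2$ with coupling constants
\[
J_\eps(x)=1_{|x|=1}+\eps\,|x|^{-2-\sigma},\qquad 0<\sigma<2 .
\]
Let $\eta=\eta(\beta)$ be the decay exponent of the nearest-neighbour model in its Berezinskii--Kosterlitz--Thouless (BKT) phase. Sak's criterion (1973) predicts that a weak long-range tail becomes relevant at $\sigma=2-\eta$. We prove this throughout the BKT phase. If $\sigma>2-\eta$, a weak tail is invisible: it creates no magnetisation, and its effect on the decay exponent vanishes with $\eps$. If $\sigma<2-\eta$, every tail magnetises the system, and the magnetisation is $\eps^{\frac{\eta}{2(2-\sigma-\eta)}+o(1)}$. At the BKT point, every $\eps>0$ creates order if and only if $\sigma\le 7/4$.

The proof has three ingredients:
\begin{enumerate}
\item a block-average extension of the spin field, which localises the tail in a half-space;
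\item complex spin waves with correctors, whose cost is given by the true stiffness;
\item an induction on the height in the half-space.
\end{enumerate}
The relation between $\eta$ and the stiffness of the nearest-neighbour model, and the behaviour of that model at the BKT point, are taken from recent preprints of OpenAI.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context.}

Take a critical short-range ferromagnet on $\Z^d$, with correlations decaying like $|x|^{-(d-2+\eta)}$, and add couplings proportional to $|x|^{-d-\sigma}$. For which $\sigma$ does the large-scale behaviour change? Fisher, Ma and Nickel \cite{FMN} placed the threshold at $\sigma=2$, where the second moment of the couplings diverges. Sak \cite{Sak} argued that the correct threshold is
\begin{equation}\label{e.sak}
\sigma=2-\eta .
\end{equation}
In renormalisation group language, the amplitude of the tail should scale with exponent $2-\sigma-\eta$ at the short-range fixed point. See \cite{BRRZ} for a modern account.

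We study this question for the planar XY model. The configurations are $\theta\in\T^{\Z^2}$, with $\T=\R/2\pi\Z$, and the formal Hamiltonian is
\begin{equation}\label{e.H}
-\sum_{\{x,y\}}J_\eps(x-y)\cos(\theta_x-\theta_y),\qquad J_\eps(x)=1_{|x|=1}+\eps|x|^{-2-\sigma},
\end{equation}
where $|\cdot|$ is the Euclidean norm. Since $\eta$ varies with the temperature here, \eqref{e.sak} predicts a whole curve. The following is known or conjectured.

\begin{itemize}
\item When $\eps=0$, there is a phase with power-law decay \cite{FS}, see also \cite{AHPS}. More precisely, correlations decay exponentially below some $\bkt\in(0,\infty)$, and are at least $1/(8|x|)$ for $\beta\ge\bkt$ \cite{vEL}. It was recently shown in \cite{OAIa} that the exponent $\eta(\beta)$ exists for all $\beta\geq\bkt$ and that $\eta(\bkt)=1/4$.

\item When $\sigma\ge2$, the rotation symmetry is never broken \cite{Pfi,ISV}. The method of McBryan and Spencer \cite{MS} gives power-law upper bounds for $\sigma>2$ \cite{MMR,GV}, with an exponent which is not sharp.

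\item When $\sigma<2$ and $\eps>0$, there is a magnetisation at low temperature \cite{KP,FILS}. Mermin--Wagner arguments do not apply as they stand, because the random walk with rates $J_\eps$ is transient.

\item Giachetti, Defenu, Ruffo and Trombettoni \cite{GDRT} predicted that the BKT phase is stable where $\sigma>2-\eta(\beta)$, so that a part of it survives for $7/4<\sigma<2$. This is disputed. Simulations with pure power-law couplings were interpreted in \cite{XYZ,YXZ} as evidence for the threshold $\sigma=2$, and it is argued in \cite{PFD} that the BKT phase is unstable for every $\sigma\le2$. The problem is described as open in \cite{Gia}.
\end{itemize}

\subsection{Main results.}

Fix $\sigma\in(0,2)$. Let $\av{\cdot}_{\beta,\eps}$ be the infinite-volume state of \eqref{e.H} at inverse temperature $\beta$, with wired boundary conditions $\theta\equiv0$. Set
\[
G_{\beta,\eps}(x):=\av{\cos(\theta_0-\theta_x)}_{\beta,\eps},\qquad m(\beta,\eps):=\av{\cos\theta_0}_{\beta,\eps}.
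\]
Let $G^0_\beta$ be the two-point function of the nearest-neighbour model with free boundary conditions. For $\beta\ge\bkt$ one has $G^0_\beta(x)=|x|^{-\eta(\beta)+o(1)}$ with $0<\eta(\beta)\le1/4$, see Theorem \ref{th.input} below.

\begin{theorem}\label{th.main}
Let $\beta\ge\bkt$, $\eta=\eta(\beta)$ and $\gamma>0$.
\begin{enumerate}
\item If $\sigma>2-\eta$, there exist $\eps_0,C>0$ such that for all $\eps\le\eps_0$ we have $m(\beta,\eps)=0$ and
\[
C^{-1}|x|^{-\eta-\gamma}\le G_{\beta,\eps}(x)\le C|x|^{-\eta+\gamma}\qquad\text{for all }x\neq0 .
\]
\item If $\sigma<2-\eta$, then $m(\beta,\eps)>0$ for all $\eps>0$. Let $\xi:=\eps^{-1/(2-\sigma-\eta)}$. There exists $C>0$ such that for all $\eps\in(0,1]$,
\[
C^{-1}(|x|\wedge\xi)^{-\eta-\gamma}\le G_{\beta,\eps}(x)\le C(|x|\wedge\xi)^{-\eta+\gamma}\qquad\text{for all }x\neq0 .
\]
In particular, $m(\beta,\eps)=\eps^{\frac{\eta}{2(2-\sigma-\eta)}+o(1)}$ as $\eps\to0$.
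\end{enumerate}
\end{theorem}

This gives both the threshold \eqref{e.sak} and the crossover exponent $2-\sigma-\eta$. At the BKT point we can also decide the borderline case.

\begin{corollary}\label{c.crit}
One has $m(\bkt,\eps)>0$ for all $\eps>0$ if and only if $\sigma\le7/4$. If $\sigma<7/4$, then $m(\bkt,\eps)=\eps^{\frac1{14-8\sigma}+o(1)}$ as $\eps\to0$.
\end{corollary}

To describe the phase diagram, define
\begin{gather*}
\beta_\chi(\eps):=\inf\Big\{\beta:\sum_xG_{\beta,\eps}(x)=\infty\Big\},\qquad \beta_c(\eps):=\inf\{\beta:m(\beta,\eps)>0\},\\
\beta_*(\sigma):=\inf\{\beta\ge\bkt:\eta(\beta)\le2-\sigma\}.
\end{gather*}
The last quantity is finite, since $\eta(\beta)\to0$ as $\beta\to\infty$ by \cite{FS}.

\begin{theorem}\label{th.diagram}
For every $\sigma\in(0,2)$,
\[
\lim_{\eps\downarrow0}\beta_\chi(\eps)=\bkt\qquad\text{and}\qquad\lim_{\eps\downarrow0}\beta_c(\eps)=\beta_*(\sigma).
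\]
Furthermore, $\beta_*(\sigma)>\bkt$ if and only if $\sigma>7/4$.
\end{theorem}

Let us comment on these statements.
\begin{enumerate}
\item For every $\sigma\in(7/4,2)$ and small $\eps$, the model has the three phases predicted in \cite{GDRT}. For $\sigma\le7/4$, the width of a possible intermediate phase tends to zero with $\eps$.

\item Let $2-\sigma<\alpha<1/4$ and let $\eps$ be small. By monotonicity in $\beta$, the bound $G_{\beta,\eps}(x)\le C|x|^{-\alpha}$ holds at the critical point $\beta_\chi(\eps)\le\bkt$. So the critical decay exponent is not the long-range value $2-\sigma$ of \cite{FMN}, although $\sigma<2$.

\item By Ginibre's inequality, item (1) of Theorem \ref{th.main} holds for any ferromagnetic tail bounded by $\eps|x-y|^{-2-\sigma}$, and item (2) for any tail comparable to it.

\item Our results concern the stability of the short-range phase, so $\eps$ is small in the upper bounds. They rule out the general instability proposed in \cite{PFD}. They do not locate the transitions of the particular model simulated in \cite{XYZ,YXZ}.
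\end{enumerate}

The core of the paper is the following finite-size criterion. It involves the stiffness $\Upsilon_\ell(\beta)$ of the nearest-neighbour model in one box of side $\ell$, defined in \eqref{e.stiff}.

\begin{proposition}\label{pr.key}
Let $\beta>0$, $\ell\ge2$ and $0<\alpha<\alpha'\le1/2$, with $\alpha\ne2-\sigma$. Assume that
\begin{equation}\label{e.fs}
2\pi\alpha'\Big(\Upsilon_\ell(\beta)+\frac\beta\ell\Big)\le1 .
\end{equation}
Then there exist $c,C>0$ such that, for all $\eps\ge0$ and all real $N\ge1$ which satisfy $\eps N^{(2-\sigma-\alpha)_+}\le c$,
\[
G_{\beta,\eps}(x)\le CN^{-\alpha}\qquad\text{whenever }|x|\ge N .
\]
\end{proposition}

\begin{remark}
Proposition \ref{pr.key} and its counterpart in the ordered regime, Proposition \ref{pr.IR}, rely only on classical inequalities. The preprints \cite{OAIa,OAIb}, which concern the case $\eps=0$, enter only through Theorem \ref{th.input}. That theorem shows that our two propositions meet at the same value of $\sigma$, and it supplies the behaviour at $\bkt$.
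\end{remark}

\subsection{Idea of proof of our main Theorem \ref{th.main}.}

The lower bounds follow quickly from Ginibre's inequality and the infrared bound. For the upper bounds, one would like to translate $\theta\to\theta+ia$ by a logarithmic spin wave $a$, as in \cite{MS}. There are two obstacles. At scale $\rho$, the tail contributes $\eps\rho^{2-\sigma}$ to the energy of $a$, which diverges. And even for $\eps=0$, the method gives the exponent $1/(2\pi\beta)$ instead of $\eta(\beta)$.

Our approach to the first obstacle resembles the idea used by Garban \cite{Gar} for the discrete Gaussian chain. He views a long-range interaction as the trace of a local one on a half-space, through a discrete version of the extension of Caffarelli and Silvestre \cite{CS}. He then combines complex spin waves with an analysis of where the Dirichlet energy sits. The conductances at height $t$ are of order $t^{-s}$, and the behaviour changes at $s=1$: for $s<1$ the energy spreads into the bulk, and for $s>1$ it stays near the boundary. Our tail corresponds to $s=\sigma-1<1$, see \cite[Appendix A]{Gar}. The proof goes as follows.

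\begin{enumerate}
\item We extend the \emph{spin field} $e^{i\theta}$ to the half-space. Its extension $M$ has $|M|^2\approx t^{-\eta}$ at height $t$, and the cost of rotating $M$ is proportional to $|M|^2$. So a spin wave feels the dressed conductances $t^{-(s+\eta)}$. The condition $s+\eta>1$, which keeps the energy near the boundary, is exactly Sak's condition $\sigma>2-\eta$. (The dressing of long couplings by a squared magnetisation is familiar from the Thouless effect \cite{ACCN}.)

\item To exploit this, we do not bound the factor produced by the tail by its supremum. We absorb it into the measure, which increases the long-range couplings. The decay of $|M|^2$ at one height is then controlled by its decay at lower heights, in a model with larger couplings. The total increase remains harmless, so one can argue by induction on the height.

\item For the second obstacle, we let the spin wave depend on $\theta$ inside each $\ell\times\ell$ cell. The added term is a corrector, in the spirit of the homogenisation approach of \cite{NS}. It replaces $\beta$ by the stiffness of the cell. For $\eps=0$ the resulting bound is already in \cite{OAIa}, where it is proved with the dual height function. Our argument stays on the spin side, which allows us to add the non-planar tail.
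\end{enumerate}

\section{Preliminaries}

\subsection{Gibbs states and correlation inequalities.}

Let $K_{xy}=K_{yx}\ge0$ satisfy $\sup_x\sum_yK_{xy}<\infty$. A probability measure $\mu$ on $\T^{\Z^2}$ is a \textbf{Gibbs state} for $K$ if, for each finite $V$, the conditional law of $\theta_V$ given $\theta_{V^c}$ has density proportional to
\[
\exp\Big(\sum_{\{x,y\}\cap V\ne\emptyset}K_{xy}\cos(\theta_x-\theta_y)\Big).
\]
It is of \textbf{positive type} if $\mu(e^{i\sum_x q_x\theta_x})\ge0$ for all finitely supported $q:\Z^2\to\Z$.

Ginibre's inequality \cite{Gin} states that in a finite ferromagnetic XY model, the expectations of $\cos(\sum q_x\theta_x)$ are non-negative and increase with the couplings. They also increase when spins are fixed to the value $0$. Consequently, the free and wired infinite-volume limits exist. They are Gibbs states of positive type, and they are invariant under the symmetries of $\Z^2$. Moreover $G_{\beta,\eps}$ and $m(\beta,\eps)$ increase with $\beta$ and $\eps$, and $G_{\beta,\eps}\ge G^0_\beta$.

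For a finite set $B$ we write
\[
M_B:=\frac1{|B|}\sum_{x\in B}e^{i\theta_x}.
\]
The next lemma is the inequality of Messager and Miracle-Sol\'e \cite{MM}, adapted to our setting.

\begin{lemma}\label{l.mms}
Let $G$ be either $G_{\beta,\eps}$ or $G_\beta^0$. Then $G(x)\le G(y)$ whenever $|x|_\infty\ge|y|_1$. In particular, if $B$ is a square of $N\times N$ sites, then in the corresponding state
\begin{equation}\label{e.mms}
G(x)\le\av{|M_B|^2}\qquad\text{for }|x|_\infty\ge2N .
\end{equation}
\end{lemma}

\begin{proof}
Let $x\mapsto x'$ be a reflection of $\Z^2$ in a horizontal, vertical or diagonal line, and work in a symmetric finite volume. For $x$ strictly on one chosen side of the line, write $\theta_x=u_x+v_x$ and $\theta_{x'}=u_x-v_x$. Put
\[
P_x:=e^{i\theta_x}+e^{i\theta_{x'}}=2e^{iu_x}\cos v_x,\qquad D_x:=-i(e^{i\theta_x}-e^{i\theta_{x'}})=2e^{iu_x}\sin v_x .
\]
With $K=\beta J_\eps$, the four couplings between $\{x,x'\}$ and $\{y,y'\}$ contribute
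\[
\tfrac12(K_{xy}+K_{xy'})\operatorname{Re}P_x\overline{P_y}+\tfrac12(K_{xy}-K_{xy'})\operatorname{Re}D_x\overline{D_y}
\]
to the exponent of the Gibbs weight, and $K_{xy}\ge K_{xy'}$. Up to a constant, the other terms are polynomials with non-negative coefficients in the $P_x$, the spins on the line, and their conjugates. Every monomial in all these variables has a non-negative Haar integral. Expanding the exponential gives
\[
0\le\av{\operatorname{Re}D_x\overline{D_y}}=2\av{\cos(\theta_x-\theta_y)}-2\av{\cos(\theta_x-\theta_{y'})}.
\]
In infinite volume, the horizontal and vertical reflections now give $G(x)\le G(|x|_\infty e_1)\le G(|y|_1e_1)$. The diagonal ones give $G(|y|_1e_1)\le G(y)$.
\end{proof}

\begin{lemma}\label{l.m}
We have $G_{\beta,\eps}\ge m(\beta,\eps)^2$, and $G_{\beta,\eps}(x)\to m(\beta,\eps)^2$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
Since $\av{|M_B|^2}\ge m^2$ for arbitrarily large squares $B$, we have $\limsup_{x\to\infty}G(x)\ge m^2$. Lemma \ref{l.mms} then gives $G\ge m^2$. Next, fix all spins to $0$ outside two boxes of radius $r$ centred at $0$ and $x$. This increases $G(x)$. The boxes decouple as $|x|\to\infty$, so $\limsup G$ is at most the squared magnetisation at the centre of a wired box of radius $r$. Let $r\to\infty$.
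\end{proof}

\subsection{The stiffness of the nearest-neighbour model.}

For $\ell\ge2$, let $Q=\{0,\dots,\ell\}^2$, $Q^\circ=\{1,\dots,\ell-1\}^2$ and $\partial Q=Q\setminus Q^\circ$. Let $E(Q)$ be the set of nearest-neighbour edges with an endpoint in $Q^\circ$, each with a fixed orientation. For $\omega\in\R^{\partial Q}$, set
\[
H(\theta):=-\beta\sum_{e\in E(Q)}\cos\nabla_e\theta,\qquad Z(\omega):=\int_{\T^{Q^\circ}}e^{-H(\theta)}\,d\theta_{Q^\circ}\quad\text{with }\theta_{\partial Q}=\omega .
\]
Let $\nu_\omega$ be the associated probability measure and let $F:=-\log Z$. The function $F$ is smooth, even, and invariant under adding a constant to $\omega$. For $p\in\R^2$, let $v_p(x):=p\cdot x$. By the symmetries of the square, there is a number $\Upsilon_\ell=\Upsilon_\ell(\beta)$, the \textbf{stiffness}, such that
\begin{equation}\label{e.stiff}
\frac{d^2}{dt^2}\Big|_{t=0}F(tv_p)=\ell^2\,\Upsilon_\ell\,|p|^2\qquad\text{for all }p\in\R^2 .
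\end{equation}

\begin{theorem}[\cite{OAIa,OAIb}]\label{th.input}
Let $\beta\ge\bkt$.
\begin{enumerate}
\item The limit $\Upsilon(\beta)=\lim_{\ell\to\infty}\Upsilon_\ell(\beta)$ exists and belongs to $[2/\pi,\infty)$.
\item $G^0_\beta(ne_1)=n^{-\eta(\beta)+o(1)}$ as $n\to\infty$, where $\eta(\beta)=1/(2\pi\Upsilon(\beta))$.
\item $\eta(\bkt)=1/4$. More precisely, $G^0_{\bkt}(ne_1)\sim c\,n^{-1/4}(\log n)^{1/8}$ for some $c>0$.
\end{enumerate}
\end{theorem}

Items (1), (2) and the value $1/4$ are proved in Sections 2, 4 and 6 of \cite{OAIa}. The logarithmic factor is the main theorem of \cite{OAIb}. We need it only for the case $\sigma=7/4$ of Corollary \ref{c.crit}. By Lemma \ref{l.mms}, item (2) extends to all directions.

Let us match the notations. In \cite{OAIa}, $h$ is the $2\pi\Z$-valued height function on the $\ell\times\ell$ faces of $Q$, with free boundary conditions and Bessel weights $I_{\nabla h/2\pi}(\beta)$. The variable $X$ is the difference between the averages of $h$ on the rightmost and leftmost columns. The results are stated for $a(\beta)=\lim_\ell\operatorname{Var}X$, in the form $a\geq 8\pi$, $\eta=2\pi/a$ and $a(\bkt)=8\pi$. Now take $p=e_2$, translate $\theta$ by $tv_p$ in $Z(tv_p)$, and expand each edge weight in Fourier series. This gives a sum over integer currents on $E(Q)$ which are divergence-free in $Q^\circ$, that is, over rotated gradients of $h/2\pi$. We obtain $Z(tv_p)/Z(0)=\mathbb E[e^{it\ell X/2\pi}]$. Hence $\Upsilon_\ell=\operatorname{Var}X/4\pi^2>0$ and $\Upsilon=a/4\pi^2$.

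\section{Complex spin waves with correctors}

We first show that no boundary condition makes a cell stiffer than the constant one. The proof is the XY version of the argument of Regev and Stephens-Davidowitz \cite{RSD}, written with Ginibre's duplicated variables.

\begin{lemma}\label{l.hess}
For all $\omega\in\R^{\partial Q}$ and $p\in\R^2$, we have $\frac{d^2}{dt^2}\big|_{t=0}F(\omega+tv_p)\le\ell^2\Upsilon_\ell|p|^2$.
\end{lemma}

\begin{proof}
The map $(\varphi,\psi)\mapsto(\varphi+\psi,\varphi-\psi)$ preserves Haar measure. Therefore
\begin{equation}\label{e.dup}
Z(u+u')Z(u-u')=\iint\exp\Big(2\beta\sum_{e\in E(Q)}\cos\nabla_e\varphi\,\cos\nabla_e\psi\Big)\,d\varphi_{Q^\circ}\,d\psi_{Q^\circ},
\end{equation}
where $\varphi=u$ and $\psi=u'$ on $\partial Q$. Expanding the exponential shows that this is a positive semi-definite kernel in $(u,u')$. The Cauchy--Schwarz inequality at $u=\frac{\omega+\omega'}2$, $u'=\frac{\omega-\omega'}2$ reads
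\[
Z(\omega)^2Z(\omega')^2\le Z(\omega+\omega')Z(\omega-\omega')Z(0)^2 .
\]
Equivalently, $F(\omega+\omega')+F(\omega-\omega')-2F(\omega)\le2F(\omega')-2F(0)$. Take $\omega'=tv_p$, divide by $t^2$ and let $t\to0$.
\end{proof}

Next we write this second derivative as the mean of a local energy.

\begin{lemma}[Corrector]\label{l.corr}
For each $p\in\R^2$ there is a smooth map $\chi^p:\T^Q\to\R^Q$, linear in $p$ and with zero components on $\partial Q$, with the following property. Let $D\chi^p:=(\partial\chi^p_x/\partial\theta_y)_{x,y\in Q^\circ}$ and
\[
W^p(\theta):=\beta\sum_{e\in E(Q)}\cos(\nabla_e\theta)\,\big(\nabla_e(v_p+\chi^p)\big)^2+\tr\big[(D\chi^p)^2\big].
\]
Then $\nu_\omega(W^p)\le\ell^2\Upsilon_\ell|p|^2$ for every $\omega$.
\end{lemma}

\begin{proof}
Let $Y:=\sum_{x\in Q}v_p(x)\,\partial H/\partial\theta_x$ and $f:=e^{-H}(Y-\nu_\omega(Y))$, where $\omega=\theta_{\partial Q}$. The function $f$ is smooth on $\T^Q$, and its integral over $\theta_{Q^\circ}$ vanishes. Let grad, div and $\Delta$ be the usual operators on the flat torus $\T^{Q^\circ}$, and define $\chi=\chi^p:=e^H\operatorname{grad}\Delta^{-1}f$. It is linear in $p$. It is smooth in all the variables, since $\Delta^{-1}$ is a bounded Fourier multiplier. From $\operatorname{div}(e^{-H}\chi)=f$ we get
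\begin{equation}\label{e.cell}
\operatorname{div}\chi-\chi\cdot\operatorname{grad}H-Y=-\nu_\omega(Y).
\end{equation}
Fix $\omega$. For small real $t$, a change of variables in $\T^{Q^\circ}$ gives
\[
Z(\omega+tv_p)=\int e^{-H(\theta+t(v_p+\chi(\theta)))}\det(I+tD\chi)\,d\theta_{Q^\circ},\qquad\theta_{\partial Q}=\omega .
\]
By \eqref{e.cell}, the logarithm of the integrand is $-H-t\nu_\omega(Y)-\frac{t^2}2W^p+O(t^3)$. The first-order term does not depend on $\theta_{Q^\circ}$. Hence $\frac{d^2}{dt^2}\big|_{t=0}F(\omega+tv_p)=\nu_\omega(W^p)$, and Lemma \ref{l.hess} concludes.
\end{proof}

Finally, complex translations are allowed to depend on the configuration.

\begin{lemma}\label{l.contour}
Let $V$ be finite, let $f$ be entire on $\mathbb C^V$ and $2\pi$-periodic in each variable, and let $b:\T^V\to\R^V$ be smooth, with Jacobian matrix $Db$. Then
\[
\int_{\T^V}f(\theta)\,d\theta=\int_{\T^V}f(\theta+ib(\theta))\det(I+iDb(\theta))\,d\theta .
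\]
\end{lemma}

\begin{proof}
The function $t\mapsto\int f(\theta+tb)\det(I+tDb)\,d\theta$ is entire. By a change of variables it is constant for small real $t$. So its values at $0$ and $i$ agree.
\end{proof}

\section{A block-average extension of the spin field}

Fix an integer $\Lambda\ge2$ and let $\rho_j:=\Lambda^j$ for $j\ge0$. A \textbf{$j$-block} is a set $\rho_jz+\{0,\dots,\rho_j-1\}^2$ with $z\in\Z^2$. Each $(j+1)$-block is the parent of $\Lambda^2$ $j$-blocks. We think of a $j$-block as a point of the half-space at height $\rho_j$, and we give the horizontal edges at this height the conductance
\[
c_j:=\rho_j^{2-\sigma}.
\]
This is the conductance of a cube of side $\rho_j$ at height $\rho_j$, for the weight $t^{1-\sigma}$ of \cite{CS,Gar}. The map $B\mapsto M_B$ extends the spin field to this half-space. It is harmonic for the walk which steps from a block to a uniformly chosen child. In \cite{Gar} the trace of the extension has to reproduce the interaction exactly. An inequality is enough for us, which is why block averages suffice.

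The \textbf{level} of a pair $x\ne y$ is $j(x,y):=\min\{j\ge0:|x-y|\le\rho_j\}$. If $j(x,y)=j$, then $|x-y|\ge\rho_j/\Lambda$, and the $j$-blocks of $x$ and $y$ are equal or adjacent (possibly by a corner). So pairs of level $j$ are local at height $\rho_j$. The next lemma shows that they act with the dressed conductance $c_jg_j$.

\begin{lemma}[Dressed trace inequality]\label{l.trace}
Let $\mu$ be of positive type and let $k\ge0$. Assume that $\mu(|M_B|^2)\le g_j$ for all $j\le k$ and all $j$-blocks $B$. Then for every finite union $U$ of $k$-blocks and every $j\ge0$,
\[
\sum_{x\in U}\ \sum_{y:\,j(x,y)=j}\frac{\mu(\cos(\theta_x-\theta_y))}{|x-y|^{2+\sigma}}\le9\Lambda^4\,c_j\,g_{j\wedge k}\,\frac{|U|}{\rho_j^2}.
\]
\end{lemma}

\begin{proof}
By convexity, $\mu(|M_B|^2)\le g_k$ for all $j$-blocks with $j>k$. Let $B_0\subset U$ be a $(j\wedge k)$-block. Let $B_1,\dots,B_9$ be the $j$-block containing it and its eight neighbours. All correlations are non-negative, so the sites $x\in B_0$ contribute at most
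\[
\Lambda^{4}\rho_j^{-2-\sigma}\sum_{i=1}^9|B_0|\,|B_i|\,\mu\big(\operatorname{Re}M_{B_0}\overline{M_{B_i}}\big)\le9\Lambda^4\rho_j^{-\sigma}|B_0|\,g_{j\wedge k},
\]
by Cauchy--Schwarz. Now sum over $B_0$.
\end{proof}

\section{Proof of Proposition \ref{pr.key} by induction on the height}

\subsection{Setting up the induction.}

Fix $\beta,\ell,\alpha,\alpha'$ as in the proposition, and fix $\Lambda$ so large that
\begin{equation}\label{e.Lambda}
49e\,\Lambda^{-\alpha'}\le\Lambda^{-\alpha}.
\end{equation}
In this section, $C$, $C_1$ and the constants in $O(\cdot)$ depend only on $\beta,\sigma,\ell,\alpha,\alpha',\Lambda$. Put $\kappa:=\beta\eps$ and fix a top level $n\ge0$. Our small parameter is
\begin{equation}\label{e.E}
\calE:=\kappa\sum_{j\ge0}\rho_j^{-\sigma}\rho_{j\wedge n}^{2-\alpha}\ \le\ C\eps\,\rho_n^{(2-\sigma-\alpha)_+}.
\end{equation}
The inequality uses $\alpha\ne2-\sigma$.

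The following weights account for the increase of the tail caused by the spin waves of levels $k,\dots,n-1$. For $0\le k\le n$ and $r\ge1$, let
\[
w_k(r):=\exp\Big(\sum_{j=k}^{n-1}\min\Big\{\frac r{\rho_j},\log\Lambda\Big\}\Big).
\]
The terms with $\rho_j\ge r$ add up to at most $2$, and each other term contributes a factor at most $\Lambda$. Therefore
\begin{equation}\label{e.w}
w_k(r)\le e^2\Lambda\Big(1\vee\frac{r\wedge\rho_n}{\rho_k}\Big).
\end{equation}

\begin{definition}
A symmetric array $L$ is \textbf{$k$-admissible} if
\[
0\le L_{xy}\le\kappa|x-y|^{-2-\sigma}w_k(|x-y|)\qquad\text{for all }x\ne y .
\]
Let $\calG_k$ be the set of Gibbs states of positive type for couplings $\beta1_{|x-y|=1}+L_{xy}$, with $L$ $k$-admissible. Let
\[
g_k:=\sup\big\{\mu(|M_B|^2):\ \mu\in\calG_k,\ B\text{ a $k$-block}\big\}\le1 .
\]
\end{definition}

Note that $\av{\cdot}_{\beta,\eps}\in\calG_n\subset\calG_{n-1}\subset\dots\subset\calG_0$. For given $x$, at most $9\rho_j^2$ sites $y$ have $j(x,y)=j$. So by \eqref{e.w}, every $k$-admissible $L$ satisfies
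\begin{equation}\label{e.first}
\sum_yL_{xy}\le\sum_yL_{xy}\,(|x-y|\wedge\rho_k)\le C\kappa\sum_{j\ge0}\rho_j^{-\sigma}\rho_{j\wedge n}\le C\calE .
\end{equation}

\subsection{One step of the induction.}

\begin{lemma}\label{l.step}
There is a constant $C_1\ge1$ for which the following holds. Let $k<n$ and $A\ge1$. Assume that $\rho_k\ge C_1$, that $\calE\le1$, and that $g_j\le A\rho_j^{-\alpha}$ for all $j\le k$. Let $B,B'$ be $k$-blocks with the same parent, whose centres are at distance $d\rho_k$ with $d>6$. Then for all $\mu\in\calG_{k+1}$,
\[
\big|\mu\big(M_B\overline{M_{B'}}\big)\big|\le(d/6)^{-\alpha'}\,g_k\,\exp\big(C_1(\rho_k^{-1}+A\calE)\big).
\]
\end{lemma}

\begin{proof}
Write $\rho=\rho_k$ and $R=d/6\in(1,\Lambda)$. Let $L$ be the $(k+1)$-admissible tail of $\mu$.

\smallskip\noindent\textbf{(1) The spin wave.}
The function $x\mapsto\min\{\log R,\log_+(2R/|x|)\}$ on $\R^2$ is $\frac12$-Lipschitz and has Dirichlet energy $2\pi\log R$. Let $\psi$ be its convolution with a fixed smooth probability density supported in the disc of radius $\frac12$. Then $\psi=\log R$ for $|x|\le\frac32$, and $\psi=0$ for $|x|\ge\frac52R$. If $z,z'$ are the centres of $B,B'$, set
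\[
a(x):=\alpha'\psi\Big(\frac{x-z}\rho\Big)-\alpha'\psi\Big(\frac{x-z'}\rho\Big).
\]
The two terms have disjoint supports, and $2\alpha'\le1$. Hence
\begin{equation}\label{e.a}
\int_{\R^2}|\nabla a|^2\le4\pi\alpha'^2\log R,\qquad|a(x)-a(y)|\le\min\Big\{\frac{|x-y|}\rho,\log\Lambda\Big\},
\end{equation}
and the second derivatives of $a$ are $O(\rho^{-2})$.

We call \emph{cells} the squares $Q=x_Q+\{0,\dots,\ell\}^2$ with $x_Q\in\ell\Z^2$. Let $p_Q:=\nabla a(x_Q)$, and call $Q$ \emph{active} if $p_Q\ne0$. We may assume that $\rho\ge2\ell$, and then no active cell meets $B\cup B'$. Comparing a Riemann sum with its integral gives
\begin{equation}\label{e.riemann}
\sum_Q\ell^2|p_Q|^2\le4\pi\alpha'^2\log R+C/\rho .
\end{equation}
Let $\chi^Q$ and $W_Q$ be the functions of $\theta_Q$ given by Lemma \ref{l.corr} with $p=p_Q$. By linearity in $p$, we have $\chi^Q,D\chi^Q=O(\rho^{-1})$ and $W_Q=O(\rho^{-2})$, uniformly in $\theta$. They vanish if $Q$ is not active. The corrected spin wave is
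\[
b_x(\theta):=a(x)+\chi_x(\theta),
\]
where $\chi_x:=\chi^Q_x$ if $x\in Q^\circ$, and $\chi_x:=0$ if $x$ is on the boundary of a cell. Let $V$ be the union of the cells which meet the support of $a$. Then $|V|\le C\rho^2$. Moreover $b$ vanishes outside $V$ and depends only on $\theta_V$.

\smallskip\noindent\textbf{(2) The complex translation.}
Condition on $\theta_{V^c}$, and apply Lemma \ref{l.contour} to the product of the Gibbs weight with
\[
M_B\overline{M_{B'}}=\rho^{-4}\sum_{x\in B,\,y\in B'}e^{i(\theta_x-\theta_y)}.
\]
Since $b=\alpha'\log R$ on $B$ and $b=-\alpha'\log R$ on $B'$, this observable is multiplied by $R^{-2\alpha'}$. We take absolute values and use $\operatorname{Re}\cos(u+iv)=\cos u\cosh v$. This gives
\begin{equation}\label{e.shift}
\big|\mu\big(M_B\overline{M_{B'}}\big)\big|\le R^{-2\alpha'}\mu\big(|M_B|\,|M_{B'}|\,e^{X_1+X_2}\big),
\end{equation}
where, with $e$ running over nearest-neighbour edges,
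\begin{align*}
X_1&:=\beta\sum_e\cos(\nabla_e\theta)\,(\cosh\nabla_eb-1)+\log|\det(I+iDb)|,\\
X_2&:=\sum_{\{x,y\}}L_{xy}\cos(\theta_x-\theta_y)\,\big(\cosh(b_x-b_y)-1\big).
\end{align*}

Let us estimate $X_1$. The rows of $Db$ indexed by boundary sites of cells vanish. A row indexed by $x\in Q^\circ$ is supported in $Q$. Hence $\det(I+iDb)=\prod_Q\det(I+iD\chi^Q)$, and for large $\rho$,
\[
\log|\det(I+iD\chi^Q)|=\tfrac12\tr\big[(D\chi^Q)^2\big]+O(\rho^{-3}).
\]
For an edge $e$ inside a cell $Q$, we have $\nabla_eb=\nabla_e(v_{p_Q}+\chi^Q)+O(\rho^{-2})$, and thus
\[
\cosh\nabla_eb-1=\tfrac12\big(\nabla_e(v_{p_Q}+\chi^Q)\big)^2+O(\rho^{-3}).
\]
Each edge either belongs to exactly one $E(Q)$, or lies on the bottom or left side of exactly one cell. Up to the error terms, these two sides of $Q$ contribute at most $\frac12\beta\ell|p_Q|^2$. There are $O(\rho^2)$ non-zero error terms, so
\begin{equation}\label{e.X1}
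X_1\le\frac12\sum_QW_Q+\frac\beta{2\ell}\sum_Q\ell^2|p_Q|^2+\frac C\rho .
\end{equation}

\smallskip\noindent\textbf{(3) Absorbing the tail into the measure.}
Define
\[
L'_{xy}:=L_{xy}\cosh(a(x)-a(y)),\qquad X_3:=\sum_{\{x,y\}}(L'_{xy}-L_{xy})\cos(\theta_x-\theta_y).
\]
For $x\ne y$, both $|a(x)-a(y)|$ and $|\chi_x-\chi_y|$ are at most $C(|x-y|\wedge\rho)/\rho$. Also $|\chi_x-\chi_y|\le C/\rho$. By the mean value theorem,
\[
\big|\cosh(b_x-b_y)-\cosh(a(x)-a(y))\big|\le C\rho^{-2}(|x-y|\wedge\rho).
\]
The left side vanishes unless $x$ or $y$ is in $V$. So \eqref{e.first} gives
\begin{equation}\label{e.X2}
|X_2-X_3|\le C|V|\rho^{-2}\calE\le C\calE .
\end{equation}

Let $\mu'$ be the probability measure with density $e^{X_3}/\mu(e^{X_3})$ with respect to $\mu$. The coefficients $L'-L$ are non-negative and have a finite sum. So $\mu'$ is a Gibbs state with tail $L'$, and expanding $e^{X_3}$ shows that it is of positive type. By \eqref{e.a} and $\cosh u\le e^{|u|}$, the array $L'$ is $k$-admissible. Thus
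\[
\mu'\in\calG_k\subset\calG_j\qquad\text{for all }j\le k .
\]

\smallskip\noindent\textbf{(4) The cost of the tail is a dressed Dirichlet energy.}
By Jensen's inequality, $1/\mu(e^{X_3})=\mu'(e^{-X_3})\ge e^{-\mu'(X_3)}$. For a pair of level $j$, \eqref{e.w} and \eqref{e.a} give
\[
L'_{xy}-L_{xy}\le\frac{C\kappa}{|x-y|^{2+\sigma}}\times
\begin{cases}(\rho_j/\rho)^2&\text{if }j\le k,\\ \rho_{j\wedge n}/\rho&\text{if }j>k.\end{cases}
\]
Only pairs meeting $V$ contribute to $X_3$. We apply Lemma \ref{l.trace} to $\mu'$, with $U$ the union of the $k$-blocks which meet $V$. Since $|U|\le C\rho^2$, we get
\begin{equation}\label{e.cost}
\log\mu(e^{X_3})\le\mu'(X_3)\le C\kappa\sum_{j\le k}c_jg_j+C\kappa\sum_{j>k}\rho_j^{-\sigma}\rho_{j\wedge n}\,\rho\,g_k\le CA\calE .
\end{equation}
In the last step we used $c_jg_j\le A\rho_j^{2-\sigma-\alpha}$ for $j\le k$, and $\rho g_k\le A\rho^{1-\alpha}\le A\rho_{j\wedge n}^{1-\alpha}$ for $j>k$.

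\smallskip\noindent\textbf{(5) Integrating out the cells.}
Let $Q$ be active. Under $\mu'$, the conditional law of $\theta_{Q^\circ}$ given all other spins is $\nu_{\theta_{\partial Q}}$ tilted by the couplings $L'$. By \eqref{e.first} and $\calE\le1$, its density with respect to $\nu_{\theta_{\partial Q}}$ is $1+O(\calE)$. Since $W_Q=O(\rho^{-2})$, Lemma \ref{l.corr} gives
\[
\mu'\big(e^{W_Q/2}\,\big|\,\theta_x,\ x\notin Q^\circ\big)\le1+\tfrac12\ell^2\Upsilon_\ell|p_Q|^2+C\calE\rho^{-2}+C\rho^{-4}.
\]
The right side is deterministic. Neither $|M_B||M_{B'}|$ nor any $W_{Q'}$ with $Q'\ne Q$ depends on $\theta_{Q^\circ}$. We can therefore integrate out the $O(\rho^2)$ active cells one after the other. Since $\mu'(|M_B||M_{B'}|)\le g_k$ by Cauchy--Schwarz, we find
\begin{equation}\label{e.cells}
\mu'\Big(|M_B|\,|M_{B'}|\prod_Qe^{W_Q/2}\Big)\le g_k\exp\Big(\frac{\Upsilon_\ell}2\sum_Q\ell^2|p_Q|^2+C\calE+C\rho^{-2}\Big).
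\end{equation}

\smallskip\noindent\textbf{(6) Conclusion.}
Combining \eqref{e.riemann}--\eqref{e.cells}, we obtain
\[
\big|\mu\big(M_B\overline{M_{B'}}\big)\big|\le g_k\,R^{-2\alpha'+2\pi\alpha'^2(\Upsilon_\ell+\beta/\ell)}\exp\big(C(\rho^{-1}+A\calE)\big).
\]
By \eqref{e.fs}, the exponent of $R$ is at most $-\alpha'$.
\end{proof}

\subsection{End of the proof of Proposition \ref{pr.key}.}

Let $k_0$ be the least integer with $\rho_{k_0}\ge2C_1$, and let $A:=\rho_{k_0}^\alpha$. Neither depends on $n$ or $\eps$. We claim that
\begin{equation}\label{e.claim}
\calE\le\frac1{2C_1A}\qquad\Longrightarrow\qquad g_k\le A\rho_k^{-\alpha}\quad\text{for all }k\le n .
\end{equation}
For $k\le k_0$ this follows from $g_k\le1$. Suppose that it holds up to $k$, where $k_0\le k<n$. Let $\mu\in\calG_{k+1}$ and let $P$ be a $(k+1)$-block. Then $\mu(|M_P|^2)$ is the average of $\mu(M_B\overline{M_{B'}})$ over all pairs of children of $P$. For pairs with $d\le6$ we use $|\mu(M_B\overline{M_{B'}})|\le g_k$. For the others we use Lemma \ref{l.step}, in which the exponential factor is at most $e$. This gives
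\[
\mu(|M_P|^2)\le e\,g_k\,\Lambda^{-2}\Big(1+\sum_{r=1}^{\Lambda}8r\,(r/6)^{-\alpha'}\Big)\le49e\,\Lambda^{-\alpha'}g_k\le\Lambda^{-\alpha}g_k ,
\]
by \eqref{e.Lambda}. So $g_{k+1}\le A\rho_{k+1}^{-\alpha}$, which proves \eqref{e.claim}.

The proposition is trivial for $N<3$. Otherwise, let $n$ be the largest integer with $3\rho_n\le N$. If $c$ is small enough, \eqref{e.E} shows that the hypothesis of \eqref{e.claim} holds. If $|x|\ge N$, then $|x|_\infty\ge2\rho_n$, and \eqref{e.mms} gives
\[
G_{\beta,\eps}(x)\le g_n\le A(3\Lambda)^\alpha N^{-\alpha}.
\]
This ends the proof. \qed

\section{Proof of the main Theorem (Theorem \ref{th.main})}

\subsection{A lower bound on the magnetisation.}

\begin{proposition}\label{pr.IR}
There is $C=C(\sigma)$ such that for all $\beta,\eps>0$ and all integers $N\ge1$,
\[
m(\beta,\eps)^2\ge G^0_\beta(2Ne_1)-\frac C{\beta\eps}\,N^{\sigma-2}.
\]
\end{proposition}

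\begin{proof}
Let $\tilde K(x):=\beta1_{|x|=1}+\beta\eps|x|_1^{-2-\sigma}\le\beta J_\eps(x)$, and consider the XY model on an even torus with the periodised couplings $\tilde K$. This model is reflection positive and satisfies the infrared bound (\cite{FILS}, see also \cite{Bis}). That is, at each non-zero frequency $q\in[-\pi,\pi]^2$ of the torus, the Fourier transform of its two-point function is at most $2/E(q)$, where
\[
E(q):=\sum_{x\ne0}\tilde K(x)(1-\cos q\cdot x)\ge c(\sigma)\,\beta\eps\,|q|^\sigma .
\]
Let $\tilde G$ be a subsequential limit of these two-point functions as the torus grows. It is the Fourier transform of a probability measure $\lambda$. Away from $0$, this measure has a density bounded by $C(\beta\eps)^{-1}|q|^{-\sigma}$. Comparing the torus with a fixed free box and with a fixed wired box, Ginibre's inequality gives $G^0_\beta\le\tilde G\le G_{\beta,\eps}$. The atom $\lambda(\{0\})$ is the limit of the averages of $\tilde G$ over large boxes. By Lemma \ref{l.m}, it is at most $m(\beta,\eps)^2$.

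Let $B$ be an $N\times N$ square and $\phi(q):=N^{-2}\sum_{x\in B}e^{iq\cdot x}$. By \eqref{e.mms} for $G^0_\beta$,
\[
G_\beta^0(2Ne_1)\le\frac1{N^4}\sum_{x,y\in B}\tilde G(x-y)=\int|\phi|^2d\lambda\le m(\beta,\eps)^2+\frac C{\beta\eps}\int_{[-\pi,\pi]^2}\frac{|\phi(q)|^2}{|q|^\sigma}\,dq .
\]
On $\{|q|\le1/N\}$ we use $|\phi|\le1$. On the complement we use $\int|\phi|^2dq=4\pi^2N^{-2}$. The last integral is thus at most $CN^{\sigma-2}$.
\end{proof}

\subsection{The case $\sigma>2-\eta$.}

By Theorem \ref{th.input}, $\Upsilon_\ell(\beta)+\beta/\ell\to1/(2\pi\eta)$. So for every $\alpha'<\eta$, condition \eqref{e.fs} holds when $\ell$ is large. Proposition \ref{pr.key} is therefore available for every $\alpha\in(0,\eta)$ different from $2-\sigma$.

Choose such an $\alpha$ larger than $2-\sigma$ and $\eta-\gamma$. The condition in the proposition is then just $\eps\le c$. Taking $N=|x|$ gives the upper bound, and Lemma \ref{l.m} gives $m(\beta,\eps)=0$. The lower bound follows from $G_{\beta,\eps}\ge G^0_\beta$. \qed

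\subsection{The case $\sigma<2-\eta$.}

Let $\eps\le1$, so that $\xi\ge1$. For the upper bound, let $\alpha\in(0,\eta)$ and $\tau:=\frac{2-\sigma-\eta}{2-\sigma-\alpha}\in(0,1)$. We apply Proposition \ref{pr.key} with
\[
N:=|x|\wedge(c/\eps)^{1/(2-\sigma-\alpha)}\ge c'(|x|\wedge\xi)^\tau .
\]
(If $N<1$, its conclusion is trivial.) We get $G_{\beta,\eps}(x)\le C(|x|\wedge\xi)^{-\tau\alpha}$, and $\tau\alpha\to\eta$ as $\alpha\uparrow\eta$.

For the lower bound, let $\eta<\zeta<2-\sigma$. There is $c>0$ such that $G^0_\beta(2Ne_1)\ge cN^{-\zeta}$ for all $N\ge1$. Apply Proposition \ref{pr.IR} with $N=\lceil C'\eps^{-1/(2-\sigma-\zeta)}\rceil$, where $C'$ is large. This gives
\[
m(\beta,\eps)^2\ge\frac c2N^{-\zeta}\ge c'\eps^{\zeta/(2-\sigma-\zeta)},
\]
which is at least $c'\xi^{-\eta-\gamma}$ when $\zeta$ is close to $\eta$. We conclude with $G_{\beta,\eps}\ge\max\{G^0_\beta,m(\beta,\eps)^2\}$. Positivity of $m$ for $\eps>1$ follows by monotonicity. The asymptotics of $m$ follow by letting $|x|\to\infty$ and using Lemma \ref{l.m}. \qed

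\subsection{Proof of Corollary \ref{c.crit}.}

For $\sigma\ne7/4$, this is Theorem \ref{th.main} with $\eta=1/4$. For $\sigma=7/4$, item (3) of Theorem \ref{th.input} shows that $N^{1/4}G^0_{\bkt}(2Ne_1)\to\infty$. For any $\eps>0$, the lower bound in Proposition \ref{pr.IR} is then positive when $N$ is large. \qed

\section{Proof of Theorem \ref{th.diagram}}

We need to know that $\eta$ cannot stay equal to $2-\sigma$ on an interval.

\begin{lemma}\label{l.strict}
The function $\beta\mapsto\eta(\beta)-\frac1{2\pi\beta}$ is non-increasing on $[\bkt,\infty)$. In particular, $\eta$ is strictly decreasing.
\end{lemma}

\begin{proof}
Let $v=v_{e_1}$. For $e\in E(Q)$, put $u_e(t):=\nu_{tv}(\cos\nabla_e\theta)$ and $s_e(t):=\nu_{tv}(\sin\nabla_e\theta)$. The first is even in $t$ and the second is odd. We use an inequality of \cite{MMP}, whose proof we recall. In the variables of \eqref{e.dup} with $u=u'=tv/2$, for any $\delta\in\R$,
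\[
\nu_0(\cos\nabla_e\theta)-\nu_{tv}\big(\cos(\nabla_e\theta-2\delta)\big)=2\,\mathbb E\big[\sin(\nabla_e\varphi-\delta)\sin(\nabla_e\psi-\delta)\big].
\]
Here $\mathbb E$ refers to the normalised weight in \eqref{e.dup}. Expanding this weight writes the right side as a sum of squares. Optimising over $\delta$, we get $u_e(t)^2+s_e(t)^2\le u_e(0)^2$. Since $0\le u_e(0)\le1$, it follows that $-u_e''(0)\ge s_e'(0)^2$.

Now $\frac d{dt}F(tv)=\beta\sum_e(\nabla_ev)\,s_e(t)$ and $\partial_\beta F(tv)=-\sum_eu_e(t)$. Moreover $\sum_e(\nabla_ev)^2\le\ell^2$. By Cauchy--Schwarz,
\[
(\ell^2\Upsilon_\ell)^2\le\beta^2\ell^2\sum_es_e'(0)^2\le-\beta^2\ell^2\sum_eu_e''(0)=\beta^2\ell^4\,\partial_\beta\Upsilon_\ell .
\]
So $1/\Upsilon_\ell-1/\beta$ is non-increasing in $\beta$. Let $\ell\to\infty$.
\end{proof}

\noindent\textbf{The limit of $\beta_\chi$.}
Since $G^0_{\bkt}$ is not summable, $\beta_\chi(\eps)\le\bkt$. For the other direction we use the Simon--Lieb--Rivasseau inequality \cite{Lie,Riv}, in the form derived in \cite{BFS}. For a finite set $D\ni0$ and $z\notin D$, it gives
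\[
G_{\beta,\eps}(z)\le\sum_{y\notin D}P(y)\,G_{\beta,\eps}(z-y),\qquad P(y):=\beta\sum_{x\in D}\av{\cos(\theta_0-\theta_x)}^{\mathrm{free}}_{D,\beta,\eps}\,J_\eps(x-y).
\]
(Apply it in a finite volume whose exterior is collapsed to one vertex, and pass to the limit.) Let $\beta<\bkt$. By exponential decay, there is a box $D$ such that $\sum_{y\notin D}P(y)<1$ for $\eps=0$. By continuity, this remains true for small $\eps$. Setting $P=0$ on $D$ and iterating $G\le1_D+P*G$, we find that $G_{\beta,\eps}$ is summable. Hence $\beta_\chi(\eps)\to\bkt$. By Lemma \ref{l.m}, we also have $m(\beta,\eps)=0$ for such $\beta$ and $\eps$.

\smallskip
\noindent\textbf{The limit of $\beta_c$.}
If $\beta>\beta_*(\sigma)$, then $\eta(\beta)<2-\sigma$ by Lemma \ref{l.strict}, so $m(\beta,\eps)>0$ for all $\eps>0$. If $\beta<\beta_*(\sigma)$, then either $\beta<\bkt$ or $\eta(\beta)>2-\sigma$. In both cases $m(\beta,\eps)=0$ for small $\eps$.

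\smallskip
\noindent\textbf{The threshold $7/4$.}
If $\sigma\le7/4$, then $\eta(\bkt)\le2-\sigma$, so $\beta_*(\sigma)=\bkt$. If $\sigma>7/4$, choose $2-\sigma<\alpha<\alpha'<1/4$. Then choose $\ell$ such that \eqref{e.fs} holds strictly at $\bkt$. Since $\Upsilon_\ell$ is continuous, \eqref{e.fs} holds on some interval $[\bkt,\beta_1]$ with $\beta_1>\bkt$. Proposition \ref{pr.key} with $\eps=0$ gives $\eta\ge\alpha>2-\sigma$ on this interval. Hence $\beta_*(\sigma)\ge\beta_1$. \qed

\section{Concluding remarks and Open problems}

\begin{remark}
On the curve $\sigma=2-\eta(\beta)$ itself, Proposition \ref{pr.key} with $\alpha\uparrow\eta(\beta)$ shows that $m(\beta,\eps)$ is smaller than any power of $\eps$. By Corollary \ref{c.crit}, it is nevertheless positive at the endpoint $\beta=\bkt$. We do not decide whether it is positive on the rest of the curve.
\end{remark}

\begin{OP}
Fix $\sigma>7/4$ and a small $\eps>0$. Show that the decay exponent exists in the intermediate phase, and that it equals $1/4$ at $\beta_\chi(\eps)$ and $2-\sigma$ at $\beta_c(\eps)$. Theorem \ref{th.main} determines exponents only up to an error which vanishes with $\eps$.
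\end{OP}

\begin{OP}
For $\sigma\le7/4$, show that $\beta_\chi(\eps)=\beta_c(\eps)$ for every $\eps>0$. Theorem \ref{th.diagram} gives this only in the limit $\eps\to0$. A version of Theorem \ref{th.input} for non-planar interactions seems to be needed.
\end{OP}

\begin{OP}
Prove the analogue of item (1) of Theorem \ref{th.main} for the critical planar Ising model. Lemma \ref{l.trace} still applies, but there are no spin waves and the temperature has to be tuned with $\eps$.
\end{OP}

\end{document}
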